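\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[totalwidth=14cm,totalheight=21cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\sE}{\mathcal E}
\newcommand{\sH}{\mathcal H}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\diam}{diam}
\title{Random Circle Packings Converge to Extremal Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We triangulate a closed hyperbolic surface $Y$ finely at random, and realize the triangulation as a circle packing of a complex projective structure on an arbitrary Riemann surface $X$ of the same genus. We prove that the resulting maps $X\to Y$ converge to the unique minimizer of a convex mean distortion. The Beltrami coefficient of the limit is a nonnegative function times $\bar q/|q|$, where $q$ is the limiting direction of the Schwarzian derivatives.
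\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Thurston proposed that the correspondence between two circle packings with the same nerve be regarded as a discrete conformal map. Rodin and Sullivan \cite{RS} justified the name: in the plane, such correspondences converge to the Riemann map.

On a closed surface $\Sigma$ of genus at least two, round disks make sense in any complex projective structure. Kojima, Mizushima and Tan \cite{KMT} conjectured that, given a triangulation of $\Sigma$, every Riemann surface structure on $\Sigma$ underlies exactly one projective structure with a packing of that nerve. Bonsante and Wolf \cite{BW} showed that these packings form a manifold of dimension $6g-6$. Building on this, Li and Xiang \cite{LX} have just given a proof of the conjecture.

So there are discrete conformal maps, as fine as we please, between any two Riemann surfaces of the same genus. If the surfaces are different, these maps cannot approach a conformal map. Do they converge, and to what? This paper answers the question for random nerves. The maps converge to the solution of an extremal problem of the kind that Ahlfors \cite{Ah} introduced to prove Teichm\"uller's theorem.

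Fix a hyperbolic structure $Y$ on $\Sigma$. Let points fall on $Y$ one after another, uniformly and independently. Accept a point if it is the first to fall in some disk of radius $1/n$, and no point accepted earlier is within distance $1/n$. Let $\tau_n$ be the Delaunay triangulation of the accepted points.

Let $X$ be any complex structure on $\Sigma$, and consider the projective structure on $X$ packed with nerve $\tau_n$. Its Schwarzian derivative relative to the Fuchsian structure is a holomorphic quadratic differential $q_n$. A \emph{packing map} $h_n:X\to Y$ is a homeomorphism, homotopic to the identity, that carries the nerve of the packing onto $\tau_n$. Any two packing maps are at distance $O(1/n)$.

Let $\sH$ be the set of continuous $W^{1,2}$ maps $g:X\to Y$ that are homotopic to the identity and have Jacobian $J_g\ge0$ almost everywhere. Let $K_g$ be the ratio of the larger to the smaller singular value of $Dg$. For a convex function $\Psi$ of linear growth, the \emph{mean distortion} is
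\begin{equation}\label{eq:E}
\sE(g)=\int_X\Psi(K_g)\,J_g .
\end{equation}
Where $J_g=0$, the integrand has its limiting value $\Psi'(\infty)|Dg|^2$. For a diffeomorphism, $\sE(g)=\int_Y\Psi(K_{g^{-1}})$.

\begin{thm}\label{thm:main}
There is a convex, strictly increasing function $\Psi$ on $[1,\infty)$, of linear growth and with $\Psi(1)=0$, such that the following holds for all $\Sigma$, $X$ and $Y$.
\begin{enumerate}[(i)]
\item The mean distortion has exactly one minimizer $h$ in $\sH$. The packing maps $h_n$ converge to $h$ uniformly, in probability.
\item Suppose that $X\ne Y$ in Teichm\"uller space. There is a constant $C$ such that $n^2/C\le\|q_n\|\le Cn^2$ with probability tending to one. The differentials $q_n/\|q_n\|$ converge in probability to a nonrandom $q$. The Beltrami coefficient of $h$ is $k\,\bar q/|q|$ for a function $0\le k\le1$.
\end{enumerate}
\end{thm}

Here $\|\cdot\|$ is the $L^1$ norm. Thus the limit, like a Teichm\"uller map or a harmonic map, stretches along the trajectories of a holomorphic quadratic differential. That differential is read off from the projective structures.

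The function $\Psi$ is a Legendre transform of an averaged Colin de Verdi\`ere functional; see \eqref{eq:Psi}. We have no closed formula for it. The map $h$ has connected fibers, but we do not claim that it is injective. The proof uses the sampling rule only through Lemma~\ref{lm:model}. It needs bounded valence, so it does not cover the Delaunay triangulation of an unthinned Poisson process.

\subsection{Discussion of the literature}
The convergence theorem of \cite{RS} was extended to arbitrary nerves by He and Schramm \cite{HS2}, and to equilateral surfaces by Bowers and Stephenson \cite{BS}. The closest predecessor of Theorem~\ref{thm:main} is the theorem of Ivrii and Markovi\'c \cite{IM} that packings of random Delaunay triangulations approximate the Riemann map. In all these results the limit is conformal, and the radii of the developed circles vary slowly. Here they vary exponentially across the surface.

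For projective packings with a fixed nerve, Schlenker and Yarmola \cite{SY} proved that the projection to Teichm\"uller space is proper. The conjecture for tori is due to Mizushima \cite{Mi} for one circle and to Lam \cite{La1,La2} in general. From \cite[Theorem~1.1]{LX} we need only that the packings exist. The convergence proof applies to any packings of $X$ with nerves $\tau_n$.

On the side of the limit, uniqueness theorems for maps with a holomorphic Hopf or Ahlfors--Hopf differential are proved in \cite{IO,MY}. We do not know beforehand that our limit has finite distortion, so we argue directly. We use maps to $\R$-trees, following Wolf \cite{Wo}; compare also \cite[Section~7.4]{HT}.

\subsection{Discussion of methods}
A round disk crosses a bounded amount of the grafting lamination. By a theorem of Dumas this gives $\|q_n\|\le Cn^2$. Hence, along a subsequence, $-2q_n/n^2$ converges to a differential $\phi$, and a length--area argument shows that $h_n$ converges to a Sobolev map $h$. If $\phi=0$, the packings are univalent on large patches and $h$ is conformal.

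If $\phi\ne0$, write $\phi=dw^2$ with $w=u+iv$. The developing map is essentially $e^{nw}$. The logarithmic radii of the developed circles then follow $nu$, and the directions of the edges follow $nv$. Radii and angles are dual variables for the functional of Colin de Verdi\`ere and Br\"agger \cite{CdV,Br}. After averaging, $du$ and $dv$ become dual variables for a convex function $s$ of the slope, which we call the \emph{surface tension}. Where $J_h=0$ the circles are long and thin, and we count them instead.

These relations only say that $h$ is a critical point. To show that it is a minimizer we need more than convexity: $s$ must be convex in the \emph{square} of the slope. This is the central inequality of the paper. We obtain it from packings of large tori, by Lam's comparison of discrete and smooth Dirichlet energies. The limit of the maps to the trees dual to the grafting laminations then supplies a sharp lower bound for $\sE$. Uniqueness comes from the negative curvature of $Y$.

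\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects background. Section~\ref{sec:tension} constructs the surface tension and proves its convexity properties. Section~\ref{sec:compact} proves compactness. Sections~\ref{sec:zero} and~\ref{sec:local} describe the limit when $\phi=0$ and when $\phi\ne0$. Section~\ref{sec:proof} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive constants independent of $n$. We identify $2$-forms on the Euclidean plane with numbers, and write $*$ for the rotation of covectors with $*dx=dy$. Thus $a\wedge b=\langle *a,b\rangle$.

\subsection{Projective structures and circle packings}\label{ssec:proj}
As in \cite[Section~3]{BW}, a circle packing is a finite family of disjoint round open disks whose complementary regions, the \emph{interstices}, are circular triangles. In the universal cover, the developing map is injective on each closed disk, and every interstice lies in a round disk \cite[Sections~3--4]{BW}.

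A projective structure on $X$ has a grafting lamination $\lambda$, with dual $\R$-tree $T_\lambda$ and equivariant co-collapsing map $\kappa:\tilde X\to T_\lambda$ \cite{KP,Du1}. For a measured lamination $G$, let $\phi_G$ be the holomorphic quadratic differential on $X$ whose horizontal foliation represents $G$. The map $G\mapsto\phi_G$ is a homeomorphism, homogeneous of degree two. We use three facts.
\begin{enumerate}[(T1)]
\item The map $\kappa$ is $1$-Lipschitz for the Thurston metric. This metric is the pointwise infimum of the Poincar\'e metrics of the round disks in $\tilde X$.
\item The image under $\kappa$ of a round disk has diameter at most $2\pi$.
\item The Schwarzian $q$ satisfies $\|2q+\phi_\lambda\|\le C(X)(1+\|\phi_\lambda\|^{1/2})$.
\end{enumerate}
The third is \cite[Theorem~1.1]{Du2}. For the second, recall that every maximal round disk determines a point of $T_\lambda$, and that $\kappa(z)$ is the point of a maximal disk containing $z$. The bending measure between two overlapping maximal disks is at most the angle between them \cite{EM,KP}, hence at most $\pi$. Every round disk lies in a maximal one.

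\subsection{Sobolev maps and maps to trees}\label{ssec:sob}
A map $g\in\sH$ has degree one. By smooth approximation, it pushes the measure $J_g\,dA$ forward to the area measure of $Y$.

Suppose that $g\in W^{1,2}$ is a uniform limit of homeomorphisms homotopic to the identity. Then its fibers are connected. Its coordinates satisfy the maximum principle, so it is differentiable almost everywhere \cite[Lemma~VI.4.4]{Ri}, and local degrees show that $g\in\sH$. We call $x$ \emph{regular} if $g$ is differentiable at $x$ and $J_g(x)>0$. A regular point is isolated in its fiber, so it is the whole fiber.

Let $V$ be a Lipschitz map from a surface to an $\R$-tree. By \cite{Ki}, at almost every point the rescaled pullback distances converge to a seminorm. This seminorm inherits the four-point condition of trees, so it is not a norm. It therefore equals $|dV(\cdot)|$ for a covector $dV$, defined up to sign.

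For $\phi\ne0$ we use local coordinates $w=u+iv$ with $\phi=dw^2$. We write $|f_v|$ for the metric speed of a map $f$ along vertical trajectories.

\begin{lemma}\label{lm:heights}
Let $G\ne0$ and $\phi=\phi_G$. Let $\pi_1\Sigma$ act on an $\R$-tree $T$ with translation lengths $i(G,\cdot)$. Let $f:\tilde X\to T$ be continuous, equivariant, and absolutely continuous on almost every vertical trajectory. Then $\int_X|f_v|\,du\,dv\ge\|\phi\|$.
\end{lemma}

\begin{proof}
A minimal irreducible action on an $\R$-tree is determined by its translation lengths \cite{CM}. So $T$ contains the space of horizontal leaves of $\tilde X$. The projection onto this leaf space is isometric on vertical trajectories, and is at bounded distance from $f$. Hence $f$ sends a vertical segment of length $L$ to a path of length at least $L-C$. Average over the vertical flow on the orientation cover, and let $L\to\infty$.
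\end{proof}

\subsection{Random triangulations}
We rescale $Y$ by $n$, and regard the falling points as a Poisson process in space and time, the \emph{rain}. The same rule produces a triangulation $\TT$ of $\R^2$ and triangulations of the tori $\R^2/m\mathbb Z^2$.

A \emph{patch} is a small ball $B=B(y,r)$ of $Y$, with a Poincar\'e disk coordinate on $4B$ that is centered at $y$ and has derivative $n$ there. We put $m=nr$. Circles are circles in this coordinate, so we may draw $\tau_n$ with straight edges. The \emph{view} from a point is the triangulation translated so that the point is the origin. Two views are close if they are isomorphic on a large disk, with nearby vertices.

\begin{lemma}\label{lm:model}
These triangulations have the following properties.
\begin{enumerate}[(i)]
\item Edge lengths lie in $[1,4]$, and angles are bounded below.
\item There is an event, determined by the rain in a ball of radius $2L$, on which that rain determines the triangulation in the concentric ball of radius $L$. Its probability tends to one uniformly as $L\to\infty$.
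\item The law of $\TT$ is invariant under rigid motions and ergodic under translations. The view from a point of a patch converges in law to $\TT$, dilated by a factor $1+O(r^2)$. The view on a torus converges in law to $\TT$.
\end{enumerate}
\end{lemma}

\begin{proof}
The accepted points are $1$-separated and $2$-dense, which gives (i).

Call a point a \emph{candidate} if it is the first in some unit disk. This depends on the rain within distance $2$, and a point falling at time $t$ is a candidate with probability at most $Ce^{-ct}$. Acceptance of a point is decided by the chains of candidates that start there, with decreasing times and steps of length at most $1$. By taking last exits from balls of radius $4$, we extract from a chain of diameter $L/2$ a subchain of $j\ge cL$ points, with mutual distances greater than $4$ and steps at most $5$. The expected number of such subchains starting in the ball is at most $e^{CL}C^j/j!$. This gives (ii).

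For (iii), couple the rains by an area-preserving chart. Almost surely no borderline case of the rule occurs, and (ii) applies. Ergodicity also follows from (ii).
\end{proof}

By (ii), distant views are asymptotically independent. So spatial averages of bounded local functions obey the weak law of large numbers.

\section{The surface tension}\label{sec:tension}

\subsection{Potentials and their energy}
Consider a triangulation of a planar region by straight triangles. A \emph{corner} is a triple $(e,p,e')$, where the edge $e'$ follows $e$ counterclockwise around the vertex $p$. Let $\alpha^0$ be its angle. A \emph{potential} is a real function $\theta$ on the edges. It assigns to the corner the new angle
\[
\alpha=\alpha^0+\theta(e')-\theta(e).
\]
The new angles still sum to $\pi$ in each triangle and to $2\pi$ at each interior vertex. We call $\theta$ \emph{admissible} if all $\alpha\ge0$. The \emph{energy} of a triangle $\Delta$ is then
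\[
\Phi_\Delta(\theta)=\sum_{\text{corners of }\Delta}\ \int_{\pi/3}^{\alpha}\log\tan(x/2)\,dx .
\]
It is bounded, nonnegative and strictly convex in the angles. It decreases with infinite slope when a degenerate triangle is moved toward a nondegenerate one.

A locally univalent Euclidean packing of the triangulation, with radii $e^{\rho(p)}$, defines an admissible potential. Namely, $\theta(e)$ is the angle from $e$ to the segment joining the corresponding centers, lifted so that the $\alpha$ are the angles of the triangles of centers. In such a triangle $e^{\rho(p)}\tan(\alpha/2)$ is the inradius. Hence the derivative of $\Phi_\Delta$ at $\theta$ in the direction $\zeta$ is
\begin{equation}\label{eq:Lambda}
\begin{split}
\Lambda_\Delta(\rho,\zeta)&=-\sum_{(e,p,e')}\rho(p)\big(\zeta(e')-\zeta(e)\big)\\
&=-\sum_{e=pp'\subset\partial\Delta}\zeta(e)\big(\rho(p')-\rho(p)\big).
\end{split}
\end{equation}
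We regard a linear function as a potential by evaluating it at midpoints. For linear $a,b$ we have $\Lambda_\Delta(a,b)=(a\wedge b)\area\Delta$.

Extend a potential to the plane by its value on the nearest edge. Consider random admissible potentials on $\TT$, defined up to a constant, whose joint law with $\TT$ is translation invariant. The \emph{slope} of such a potential is the linear function $b(\xi)=\mathbb E[\theta(\xi)-\theta(0)]$. Let $\sigma(b)$ be the least mean energy per unit area among those of slope $b$, and $+\infty$ if there are none.

Admissible potentials have bounded increments, so their laws form a compact convex set. Thus $\sigma$ is convex, lower semicontinuous and rotation invariant, and is bounded where it is finite. Small linear functions are admissible. So the domain of $\sigma$ is a closed disk, of radius $t_1\in(0,\infty)$. The \emph{surface tension} is the continuous convex function
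\[
s(t)=\sigma(b)-\sigma(0),\qquad t=|b|\in[0,t_1].
\]

\subsection{Homogenization}
A \emph{directed path} is a sequence of edges in which each step $e\to e'$ is a corner. Its \emph{cost} is the sum of the angles $\alpha^0$. Let $\delta(e,e')$ be the least cost from $e$ to $e'$. It is at most $C(1+|e-e'|)$. A potential is admissible exactly when $\theta(e)-\theta(e')\le\delta(e,e')$ for all $e,e'$.

\begin{lemma}\label{lm:shortcut}
Let $t<t_1$. In all patches of small enough radius, for large $n$, the following event has probability at most $Ce^{-cR}$: some directed path with one end in a given unit disk has ends at a distance $R'\ge R$ and cost less than $tR'$. The same holds in embedded disks of large tori.
\end{lemma}

\begin{proof}
We use a block argument from first passage percolation \cite{Ke}. By the subadditive ergodic theorem and isotropy, $\delta(0,\xi)/|\xi|$ converges on $\TT$ to a constant. Taking expectations for a potential of slope $t_1$ shows that this constant is at least $t_1$.

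Fix a small $\gamma$. Call a point $x$ of the grid $\gamma L\mathbb Z^2$ \emph{good} if the event of Lemma~\ref{lm:model}(ii) holds for $B(x,2L)$, and every directed path between $B(x,\gamma L)$ and the complement of $B(x,L)$ costs more than $(t_1-C\gamma)L$. Given $\varepsilon$, a point is good for $\TT$ with probability greater than $1-\varepsilon$ once $L$ is large. By Lemma~\ref{lm:model}(iii) this persists in small patches and large tori.

Cut a long path into successive crossings of such annuli, and erase loops in the sequence of centers. There remain at least $j=\lfloor R'/((1+2\gamma)L)\rfloor$ disjoint crossings with distinct centers. There are at most $(C/\gamma)^{2j}$ possible sequences of $j$ centers. Goodness has range of dependence $CL$. So the probability that $\gamma j$ centers of a given sequence are bad is at most $2^j\varepsilon^{c\gamma^3j}$. Choose $\gamma$ and then $\varepsilon$ small, and sum over $j$.
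\end{proof}

Fix a smooth function $\eta\ge0$ of integral one, supported in the unit disk. In a patch, put $\langle F\rangle=m^{-2}\sum_\Delta\eta(x_\Delta/m)F_\Delta$, where $x_\Delta$ is the barycenter. Fix a countable family of patches, with dense centers and all small rational radii.

\begin{prop}\label{pr:hom}
Every sequence of integers $n\to\infty$ has a subsequence along which the following hold almost surely.
\begin{enumerate}[(i)]
\item In each patch of the family, averages of continuous functions of the view, with continuous weights, converge to the values given by Lemma~\ref{lm:model}(iii).
\item Uniformly on compact subsets of $\tilde Y$, an edge path from $p$ to $p'$ has at least $(t_1/\pi)\,n\,d(p,p')-o(n)$ edges.
\item Let $b$ be rational with $|b|<t_1$, and let $\varepsilon>0$. In each small enough patch of the family, for large $n$, there is an admissible $\theta$ with $|\theta-b|\le\varepsilon m$ and $\langle\Phi(\theta)\rangle\le\sigma(b)+\varepsilon$.
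\end{enumerate}
\end{prop}

\begin{proof}
There are countably many assertions, so it suffices to prove each in probability. The first is the law of large numbers.

Turning around the vertices of an edge path with $N$ edges gives two directed paths, one in each direction, of total cost at most $2\pi N$. So (ii) follows from Lemma~\ref{lm:shortcut} and a union bound, after cutting the path into pieces that cross small patches.

For (iii) we patch together local potentials, as in \cite{CKP}. Choose $|b|<t<t_1$, then a small $\gamma$, then a much smaller $\varepsilon'$. Taking the conditional expectation of a minimizer for $\sigma(b)$, we may assume that it is a function of $\TT$, hence ergodic. So for large $L$, with probability greater than $1-\varepsilon'$, a square of side $L$ carries an admissible potential within $\varepsilon'L$ of $b$, with energy less than $(\sigma(b)+\varepsilon')L^2$. This property survives a small motion of the vertices, since we may multiply the potential by a number slightly less than one. It therefore has high probability in small patches too.

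Tile the patch by such squares. The \emph{core} of a square is the part at distance at least $2\gamma L$ from its boundary. Call a square \emph{good} if it has the property above, and every directed path with an end in its core and ends at distance $R\ge\gamma L$ costs at least $tR$. If $L$ is large, all but a fraction $3\varepsilon'$ of the squares are good, with probability tending to one. Indeed, the law of large numbers handles paths of bounded diameter, and Lemma~\ref{lm:shortcut} and Markov's inequality handle the rest.

On the union $S$ of the good cores, let $\theta$ be given by the local potentials. We claim that $\theta(e)-\theta(e')\le\delta(e,e')$ on $S$. For a path inside one square this is admissibility. A path that leaves the square, at $e''$ say, costs at least
\[
t\big(|e-e''|+|e''-e'|\big)\ge|b|\,|e-e'|+(t-|b|)\gamma L\ge\theta(e)-\theta(e').
\]
Hence $e\mapsto\min_{e'\in S}(\theta(e')+\delta(e,e'))$ is an admissible extension. It has bounded increments and bounded energy per triangle, and $S$ fills all but a fraction $C\gamma$ of the patch. This proves (iii).
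\end{proof}

\begin{lemma}\label{lm:liminf}
Take a sequence of patches with $m\to\infty$ in which the view from a point of density $m^{-2}\eta(\cdot/m)$ converges in law to $\TT$. If $\theta$ is admissible and $\theta=b+o(m)$, then $\liminf\langle\Phi(\theta)\rangle\ge\sigma(b)$.
\end{lemma}

\begin{proof}
Pass to a limit in law of the view together with the increments of $\theta$. The limit is translation invariant. It has slope $b$, by summation by parts against $\eta$, and its mean energy is the limit of $\langle\Phi(\theta)\rangle$.
\end{proof}

\subsection{Packings of tori}
Fix a doubly periodic triangulation of the plane. Let $\sigma_0(b)$ be the least energy per unit area of an admissible $\theta$ with $\theta-b$ periodic. This is a convex function on a compact polygon, with $0$ in its interior.

For $b$ in the interior, the minimizer has positive angles, because of the infinite slope of $\Phi_\Delta$. It depends smoothly on $b$. Criticality at an edge $pp'$ says that its two triangles give the same ratio $\cot(\alpha_p/2)/\cot(\alpha_{p'}/2)$. So the minimizer comes from a packing, with $\rho-a$ periodic for some linear $a=a(b)$. By \eqref{eq:Lambda},
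\begin{equation}\label{eq:dsigma}
d\sigma_0(b)\,\dot b=a\wedge\dot b .
\end{equation}
The quotient of the packing is a complex affine torus. In a uniformizing coordinate, the logarithm of the derivative of its developing map is affine, with periods $a+ib$. So either $a=b=0$ and the torus is Euclidean, or $a\wedge b>0$ and the developing map is $z=e^w$, where $w$ has periods $a+ib$. Composition with $z\mapsto1/z$ changes $(a,b)$ to $(-a,-b)$. Hence $\sigma_0$ is even.

\begin{prop}\label{pr:torus}
For interior $b\ne0$, $a=a(b)$, and every $b'$,
\begin{equation}\label{eq:torus}
2(a\wedge b)\big(\sigma_0(b')-\sigma_0(b)\big)\ge(b'\wedge b)^2+(a\wedge b')^2-(a\wedge b)^2 .
\end{equation}
\end{prop}

\begin{proof}
For a linear map $A:\C\to\R^2$ of positive determinant, put
\[
F_A(b)=\tfrac12|b\circ A|^2-\sigma_0(b)\det A .
\]
By \eqref{eq:dsigma}, $b$ is critical exactly when $(a+ib)\circ A$ is complex linear. Inequality \eqref{eq:torus} says that for $A=(a+ib)^{-1}$ the critical point $b$ is a global maximum.

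We first compute Hessians, following Lam \cite{La1}. The Hessian of $\sigma_0$ on $\dot b$ is the minimum of $\sum\dot\alpha^2/\sin\alpha$ per unit area, over potentials $\dot\theta$ with periods $\dot b$. Regard $\dot\theta$ as a function on the tangency points. The chords between consecutive tangency points cut the torus into polygons inscribed in the disks and one triangle around each interstice. Triangulate the polygons, and extend $\dot\theta$ affinely in $z$ on each triangle.

In the cotangent formula for the Dirichlet integral, the added diagonals have weight zero. The chord at a corner has weight $\frac12(\cot(\alpha/2)+\tan(\alpha/2))=1/\sin\alpha$. So $\sum\dot\alpha^2/\sin\alpha$ is the Dirichlet integral of the extension. It is at least that of the harmonic function with periods $\dot b$. For $b=0$ that function is affine in $z$, and the minimum equals its integral. For $b\ne0$ it is a linear function of $\log z$, and the inequality is strict.

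It follows that every nonzero critical point of $F_A$ is a nondegenerate local maximum. Suppose that $A$ does not induce the conformal structure of the Euclidean packing. Then the Hessian of $F_A$ at $0$ is the difference of two distinct positive forms of equal determinant, so $0$ is a nondegenerate saddle.

On the boundary of the polygon every admissible potential has a zero angle. Scaling it down shows that the radial derivative of $\sigma_0$ tends to $+\infty$ there. So the indices of the critical points of $F_A$ sum to one. There are therefore exactly two nonzero critical points. They are opposite, and both are global maxima. For the remaining $A$, a nonzero critical point persists under perturbation of $A$, so it too is a global maximum.
\end{proof}

\begin{thm}\label{thm:square}
The surface tension $s(t)$ is a convex function of $t^2$, and $s'(t)\ge t$.
\end{thm}

\begin{proof}
For the random triangulations of $\R^2/m\mathbb Z^2$ we have $\sigma_0(b)\to\sigma(b)$ in probability when $|b|<t_1$. The lower bound is proved as in Lemma~\ref{lm:liminf}. The upper bound is the construction of Proposition~\ref{pr:hom}(iii), made periodically; paths that wrap around the torus are cut into pieces of diameter $m/10$.

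Choose a sequence of tori along which convergence holds for all rational $b$. By convexity, the gradients converge wherever $\sigma$ is differentiable. So \eqref{eq:torus} holds for $\sigma$ at such points, with $*a=s'(t)\,b/t$ and $t=|b|$. Taking $b'=*b$ gives $s'(t)\ge t$. Taking $b'$ parallel to $b$ gives
\[
s(t')-s(t)\ge\frac{s'(t)}{2t}\,(t'^2-t^2)
\]
for almost every $t$ and all $t'$.
\end{proof}

We now define
\begin{equation}\label{eq:Psi}
\Psi(K)=\max_{0\le t\le t_1}\big(\tfrac12Kt^2-s(t)\big).
\end{equation}
This function is convex and nondecreasing, with $\Psi(1)=0$ and $\Psi'(\infty)=t_1^2/2$. By Theorem~\ref{thm:square}, a number $t>0$ attains the maximum if and only if $Kt$ belongs to the subdifferential $\partial s(t)$. The integrand of \eqref{eq:E} is $W(Dg)$, where
\begin{equation}\label{eq:W}
W(A)=\max_{|b|\le t_1}\big(\tfrac12|b\circ A|^2-s(|b|)\det A\big).
\end{equation}

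\section{Compactness}\label{sec:compact}

From now on we fix a realization and a subsequence for which Proposition~\ref{pr:hom} holds. The rest of the argument is deterministic. We give $X$ its hyperbolic metric.

Let $\lambda_n$ be the grafting laminations and $\kappa_n$ the co-collapsing maps, with the metric of $T_{\lambda_n}$ divided by $n$. Put $V_n=\kappa_n\circ\tilde h_n^{-1}$. Two points of $\tilde Y$ are joined through at most $C(n\,d(y,y')+1)$ images of disks and interstices. So (T2) gives
\begin{equation}\label{eq:Vn}
d(V_n(y),V_n(y'))\le C\big(d(y,y')+1/n\big).
\end{equation}
In particular the laminations $\lambda_n/n$ have bounded intersection numbers with each closed curve, so they stay in a compact set. By (T3), $\|q_n\|\le Cn^2$, with a nonrandom $C$. Along a subsequence,
\[
\lambda_n/n\to G,\qquad -2q_n/n^2\to\phi=\phi_G .
\]
Taking an ultralimit in \eqref{eq:Vn}, we obtain an $\R$-tree $T$ with translation lengths $i(G,\cdot)$ and an equivariant Lipschitz map $V:\tilde Y\to T$.

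Put $R_n=\min(c\|q_n\|^{-1/2},n^{-1/2})$ with $c$ small. On a ball of radius $10R_n$ the rescaled Schwarzian is small. So the developing map is injective there, and after a M\"obius transformation it is $C^1$ close to a similarity.

For a lifted disk $D$ of the packing, let $r_D=\min(\diam D,R_n)$, and let $D^+$ be its $r_D$-neighborhood. Since $D$ is round in the charts just described,
\begin{equation}\label{eq:fat}
\area\big(D\cap B(x,2r_D)\big)\ge c\,r_D^2\qquad(x\in D^+).
\end{equation}
The next lemma is a form of Schramm's transboundary length--area method \cite{Sc2}.

\begin{lemma}\label{lm:gradient}
For each set $S$ of disks of the packing there is a function $\omega_S\ge0$ on $X$ with
\[
\int_X\omega_S^2\le C\big(n^{-2}\#S+(nR_n)^{-2}\big),
\]
such that a curve $\gamma\subset\tilde X$ of diameter at least $2R_n$ meets at most $n\int_\gamma\omega_S$ lifts of disks of $S$.
\end{lemma}

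\begin{proof}
Let $\omega_S=\sum(nr_D)^{-1}1_{D^+}$, summed over the lifts. A curve as above that meets $D$ has length at least $r_D$ in $D^+$. By \eqref{eq:fat}, $\int_{D^+}\psi\le C\int_D\mathcal M\psi$ for $\psi\ge0$, where $\mathcal M$ is the maximal function. By duality and the maximal theorem,
\[
\int_X\omega_S^2\le C\sum_{D\in S}(nr_D)^{-2}\area D .
\]
A disk with $r_D<R_n$ contributes at most $Cn^{-2}$. The others contribute at most $C(nR_n)^{-2}$ in total.
\end{proof}

\begin{prop}\label{pr:compact}
A subsequence of the $h_n$ converges uniformly to a map $h\in\sH$.
\end{prop}

\begin{proof}
Take for $S$ all the disks. The resulting functions $\omega_n$ are bounded in $L^2$, and $\diam\tilde h_n(\gamma)\le C\int_\gamma\omega_n+C/n$. By the Cauchy--Schwarz inequality, around each point there is a circle of radius between $r$ and $\sqrt r$ on which $\int\omega_n\le C|\log r|^{-1/2}$. The homeomorphism $\tilde h_n$ sends the inside of this circle to the inside of its image. This gives equicontinuity.

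Apply the same inequality to parallel segments, average, and pass to a weak limit of $\omega_n$. The difference quotients of $h$ are then bounded in $L^2$. So $h\in W^{1,2}$, and Section~\ref{ssec:sob} applies.
\end{proof}

\section{The conformal case}\label{sec:zero}

\begin{prop}\label{pr:zero}
If $\phi=0$, then $h$ is conformal. In particular $X=Y$.
\end{prop}

We use two known facts. First, a triangulation of the plane satisfying Lemma~\ref{lm:model}(i) is recurrent and has bounded valence. It is therefore the nerve of a univalent packing in $\C$, unique up to similarity \cite{HS1,Sc1}. By the ring lemma \cite{RS} and compactness, every univalent packing of a large part of the triangulation has nearly the same angles as this one, far from the boundary. In particular these angles depend continuously on the view.

Second, pull back the conformal structure of $\C$ by the piecewise affine map from $\TT$ to its packing. We get a stationary, ergodic, uniformly elliptic field of symmetric matrices of determinant one. By Keller--Dykhne duality its homogenized matrix has determinant one \cite[Chapters~1 and~7]{JKO}. By isotropy it is the identity. Thus the least Dirichlet integral on a square of side $L$, with linear boundary values $b$, has expectation $(1+o(1))|b|^2L^2$ as $L\to\infty$.

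\begin{proof}[Proof of Proposition~\ref{pr:zero}]
Here $nR_n\to\infty$. By \eqref{eq:fat}, only $o(n^2)$ disks have diameter greater than $(R_n/n)^{1/2}$, and this diameter is $o(R_n)$. So for all but $o(n^2)$ vertices, a number of generations of disks tending to infinity lies in a ball where the developing map is injective and asymptotically a similarity.

Fix a patch $B$ and a linear function $b$ of its unscaled coordinate. Tile the patch by squares of side $L/n$. Call a square \emph{good} if all the vertices near it are as above. Over good squares we may take $h_n$ affine on the triangles of centers.

On the preimage of a good square, let $f_n$ be the harmonic function with boundary values $b\circ h_n$. Elsewhere put $f_n=b\circ h_n$. Then $|f_n-b\circ h_n|\le CL/n$. Use the two facts above and Proposition~\ref{pr:hom}(i), averaging over the position of the tiling. For some position, the Dirichlet integral of $f_n$ over the good part is at most $(1+\varepsilon_L+o(1))|b|^2|B|$. Here $\varepsilon_L\to0$ as $L\to\infty$, and $|B|$ is the coordinate area.

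Let $S$ consist of the disks whose vertices are within $C/n$ of a bad square. Then $\omega_S\to0$ in $L^2$. Follow a segment $\gamma$ in $h^{-1}(B)$. On meeting a disk of $S$, or an interstice bounded by three such disks, jump to the last point of $\gamma$ in its closure. Each jump changes $f_n$ by at most $CL/n$. The number of jumps is at most $C(n\int_\gamma\omega_S+1)$, and the rest of $\gamma$ lies in the good part.

Passing to weak limits as before, and then letting $L\to\infty$, we get
\[
\int_{h^{-1}(B)}|d(b\circ h)|^2\le|b|^2|B| .
\]
Summing over the two coordinates gives $\int|Dh|^2\le2\int J_h$ on $h^{-1}(B)$. So $h$ is holomorphic, and it has degree one.
\end{proof}

\section{The local structure of the limit}\label{sec:local}

In this section $\phi\ne0$. Derivatives and Jacobians are taken in the coordinates $w=u+iv$.

\subsection{Exponential charts}
In a Fuchsian chart the developing map is a ratio of solutions of $\psi''+\frac12q_n\psi=0$. Put $\phi_n=-2q_n/n^2$. On a small $w$-rectangle $U$ away from the zeros of $\phi$, the Liouville--Green approximation \cite[Chapter~6]{Ol} gives solutions
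\[
\psi_\pm=\phi_n^{-1/4}\exp\Big(\pm\frac n2\int\sqrt{\phi_n}\Big)\big(1+O(1/n)\big).
\]
So on $U$ the developing map may be taken to be exactly $z=e^{nw_n}$, for holomorphic coordinates $w_n\to w$. Replacing $w$ by $w_n$ at stage $n$ affects none of the limits below, and we write $z=e^{nw}$.

\begin{lemma}\label{lm:V}
At almost every regular point $x$ of $h$, we have $dV(h(x))\circ Dh(x)=\pm dv$.
\end{lemma}

\begin{proof}
In the chart $e^{n(w-w_0)}$, the disk with diameter $(1/M,M)$ lifts to a round disk around $w_0$ once $n$ is large. Its Poincar\'e density at $1$ tends to $1$ as $M\to\infty$. So the Thurston metric is at most $(1+o(1))\,n|dw|$, locally uniformly. By (T1), the limit $f=V\circ\tilde h$ of the $\kappa_n$ is $1$-Lipschitz for $|dw|$. Lemma~\ref{lm:heights} then forces $|f_v|=1$, hence $df=\pm dv$, almost everywhere. The chain rule applies at almost every regular point, by the push-forward property of Section~\ref{ssec:sob}.
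\end{proof}

\subsection{Regular points}
Let $B$ be a patch with $h^{-1}(\overline{4B})\subset U$. For large $n$, the disks of the patch lie in $U$. They develop to a locally univalent Euclidean packing that avoids $0$. Let $e^{\rho(p)}$ be its radii, $\theta$ its potential, and $e^{n(u_p+iv_p)}$ its centers. In the coordinate $w$ these disks are convex, of height less than $\pi/n$.

\begin{lemma}\label{lm:follow}
Uniformly over $2B$, we have $\rho(p)=nu_p+o(n)$. After adding a constant to $\theta$, we also have $\theta(e)=nv_p+o(n)$ for $p\in e$.
\end{lemma}

\begin{proof}
Put $\ell(p)=nu_p-\rho(p)>0$. Then $e^{-\ell(p)}$ is comparable to the smaller of $1$ and the diameter of $D_p$ in the coordinate $nw$. Call this minimum the size of $D_p$.

Adjacent disks have comparable sizes, by the usual proof of the ring lemma, which is local. Indeed, suppose that a neighbor of $D_p$ is far smaller than $D_p$. As the valence is bounded, there is a run of consecutive neighbors of size at most $\varepsilon R$, flanked by two of size at least $R$, where $R$ is at most the size of $D_p$. These two are distinct, since otherwise the cycle of neighbors could not enclose $D_p$. We get three disjoint disks of size at least $R$ meeting a ball of radius $C\varepsilon R$. This is impossible for small $\varepsilon$, because the exponential is injective on unit balls.

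So $\ell$ has bounded increments. By equicontinuity, given $\varepsilon$, a segment of fixed length starting in $D_p$ is mapped into $B(p,\varepsilon)$. It is covered by $O(n^2)$ disks and interstices, so some disk with vertex in $B(p,2\varepsilon)$ has diameter at least $c_\varepsilon n^{-2}$. There $\ell=O(\log n)$. Hence $\ell(p)\le C\varepsilon n+o(n)$, which proves the first claim.

The function $\theta-nv$ also has bounded increments, and $h^{-1}(3B)$ is connected. So it suffices to take two small disks in a convex subset of $h^{-1}(3B)$, and to find an edge near each of them at which the values of $\theta-nv$ differ by $o(n)$.

By Lemma~\ref{lm:gradient} and Fubini's theorem, the two disks are joined by a generic straight segment $\gamma$ that meets $N+1=O(n)$ disks of the packing. By convexity these form a simple edge path $p_0,\dots,p_N$. Draw this path in the patch, in the $z$-plane through the centers, and in the $w$-plane by taking logarithms. The change of $\theta$ along it is its total turning in the $z$-plane minus its turning in the patch. The turning in the $z$-plane is $n(v_{p_N}-v_{p_0})$ plus the turning in the $w$-plane.

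By Hopf's secant argument, the turning of a simple arc is the sum of its changes of argument as seen from its two ends. In the patch, the $j$-th nearest vertex to an end is at distance at least $c\sqrt j$. So the turning there is $O(\sum_{j\le N}j^{-1/2})=O(\sqrt n)$. In the $w$-plane, the path after its first edge can be deformed onto $\gamma$ through disks and interstices that avoid the center of $D_{p_0}$. Its change of argument about that center is thus $O(1)$, and likewise at the other end. This proves the second claim.
\end{proof}

\begin{prop}\label{pr:regular}
Let $x$ be a regular point of $h$ with $\phi(x)\ne0$. Write $Dh(x)^{-1}=a+ib$ and $t=|b|$. Then $t\le t_1$, and $*a=Kb$ with $Kt\in\partial s(t)$. Consequently
\[
W(Dh(x))=\tfrac12-s(t)J_h(x).
\]
\end{prop}

\begin{proof}
The point $x$ is its whole fiber. Choose patches of our family that contain $h(x)$ and have radii tending to zero, and in each of them choose $n$ very large. Differentiability at $x$ and Lemma~\ref{lm:follow} give, up to constants,
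\[
\rho=a+o(m),\qquad\theta=b+o(m).
\]
Let $b'$ be rational with $|b'|<t_1$. By Proposition~\ref{pr:hom} we may also arrange that Lemma~\ref{lm:liminf} applies, and that there are admissible $\theta'=b'+o(m)$ with $\langle\Phi(\theta')\rangle\le\sigma(b')+o(1)$. In particular $\sigma(b)<\infty$. By convexity,
\[
\langle\Phi(\theta')\rangle-\langle\Phi(\theta)\rangle\ge\langle\Lambda(\rho,\theta'-\theta)\rangle .
\]
Sum the first expression in \eqref{eq:Lambda} around each vertex, and the second across each edge. The weight varies by $O(1/m)$ between neighbors, so
\[
|\langle\Lambda(\rho,\zeta)\rangle|\le\frac Cm\min\big(\sup|\rho|\,\sup|d\zeta|,\ \sup|d\rho|\,\sup|\zeta|\big)
\]
for all $\rho,\zeta$, where $d$ denotes increments. We may therefore replace first $\rho$ by $a$, and then $\theta'-\theta$ by $b'-b$. In the limit,
\[
\sigma(b')-\sigma(b)\ge a\wedge(b'-b).
\]
So $*a$ is a subgradient of the radial function $\sigma$ at $b\ne0$. This is the first assertion.

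By Theorem~\ref{thm:square}, $K\ge1$ and $t$ attains the maximum in \eqref{eq:Psi}. The singular values of $Dh(x)$ are $1/t$ and $1/(Kt)$, which gives the formula.
\end{proof}

\subsection{Degenerate points}
\begin{prop}\label{pr:frozen}
At almost every point where $J_h=0$, we have $h_u=0$ and $t_1|h_v|\le1$. Consequently $W(Dh)\le\frac12$ there.
\end{prop}

\begin{proof}
Let $Q\subset U$ be a small closed square of side $l$. Let $M_n$ be the number of lifted disks that meet it. Since regular points are whole fibers,
\[
\limsup M_n/n^2\le C\area h(Q)=C\int_QJ_h .
\]
A \emph{passage} of a segment is a component of its intersection with a disk. Consecutive passages lie in equal or adjacent disks. If a segment has $N_n$ passages, Proposition~\ref{pr:hom}(ii) shows that its image under $h$ has length at most $(\pi/t_1)\liminf N_n/n$.

Horizontal segments of $Q$ whose heights agree modulo $2\pi/n$ develop onto the same radial segment. That segment meets a round disk in at most two intervals, and the developing map is injective on each disk. Hence $\int N_n\,dv\le4\pi M_n/n$. By Fatou's lemma,
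\[
\int_Q|h_u|\le C\int_QJ_h .
\]

A vertical segment develops into a circle $|z|=e^x$, with $x=nu$, and turns through the angle $nl$. Each passage, except possibly the first and the last, covers the whole arc cut from this circle by a developed disk. Let $\beta(x)$ be the angle of this arc. After a rotation the disk is $\{A|z|^2-2\operatorname{Re}z+A'<0\}$, so
\[
\cos(\beta/2)=f(x):=\tfrac12(Ae^x+A'e^{-x}).
\]
We claim that $\int_{\{0<f<1\}}f\,dx\le2$. Note that $f''=f$ and $f'^2=f^2-AA'$. If $AA'\ge0$, the set $\{0<f<1\}$ is an interval on which $|f'|\le1$, and the claim follows. If $AA'<0$, then $f$ is monotone and $f\le|f'|$, and it follows again.

Since $(\pi-\beta)^+\le\pi f^+$, each disk satisfies $\int(\pi-\beta)^+du\le2\pi/n$, the integral being taken over its full passages. The angles of the passages of one segment sum to at most $nl$. Therefore
\[
\pi\int N_n\,du\le nl^2+2\pi l+2\pi M_n/n ,
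\]
and so
\[
t_1\int_Q|h_v|\le\area Q+C\int_QJ_h .
\]
Apply Lebesgue's differentiation theorem to the two estimates.
\end{proof}

\section{Minimality and uniqueness}\label{sec:proof}

We continue to assume that $\phi\ne0$.

\begin{prop}\label{pr:min}
The map $h$ minimizes $\sE$ on $\sH$, and
\begin{equation}\label{eq:dual}
\sE(h)=\tfrac12\|\phi\|-\int_Ys(|dV|).
\end{equation}
For every minimizer $g$, at almost every point there is $t\in(0,t_1]$ such that
\begin{equation}\label{eq:inclusion}
g_u\perp g_v,\qquad|g_u|\le|g_v|=1/t,\qquad1/|g_u|\in\partial s(t).
\end{equation}
Here $\partial s(t_1)$ is understood to contain $+\infty$.
\end{prop}

\begin{proof}
Almost every point of $Y$ is the image of a regular point of $h$. By Lemma~\ref{lm:V}, at such points $dV=\pm b$, in the notation of Proposition~\ref{pr:regular}. So $V$ is $t_1$-Lipschitz. Propositions~\ref{pr:regular} and~\ref{pr:frozen} show that $\sE(h)$ is at most the right side of \eqref{eq:dual}.

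Let $g\in\sH$ and $\nu=|(V\circ\tilde g)_v|$. At almost every point there is a covector $b$ with $|b|\le t_1$ and $|b(g_v)|=\nu$. Where $J_g>0$ we take $b=dV$. Where $J_g=0$ we use $\nu\le t_1|g_v|$. By \eqref{eq:W},
\[
W(Dg)+s(|b|)J_g\ge\tfrac12|b\circ Dg|^2\ge\tfrac12\nu^2\ge\nu-\tfrac12 .
\]
Integrate, using Lemma~\ref{lm:heights} and the push-forward property. We find that $\sE(g)$ is at least the right side of \eqref{eq:dual}.

If equality holds, then almost everywhere $b$ attains the maximum in \eqref{eq:W} and $b\circ Dg=\pm dv$. So the vertical direction is one of greatest stretch, and this stretch is $1/t$ with $t=|b|$. If $J_g>0$, then $K_gt\in\partial s(t)$. If $J_g=0$, then $g_u=0$ and $t=t_1$. This is \eqref{eq:inclusion}.
\end{proof}

The next argument is a curved version of the study in \cite{IO} of the difference of two maps with the same Hopf differential.

\begin{prop}\label{pr:unique}
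The minimizer of $\sE$ on $\sH$ is unique.
\end{prop}

\begin{proof}
Let $g$ and $h$ be minimizers. Lift them to equivariant maps into the hyperboloid in $\R^{2,1}$, and let $r$ be the hyperbolic distance between the lifts. The form $\det(g,h,dh-dg)$ descends to $X$. Computing in a frame at the midpoint of $g$ and $h$, we find that its exterior derivative is
\[
\big(2\cosh r\,(J_g+J_h)-(1+\cosh r)M\big)\,du\wedge dv .
\]
Here $M=\det(g_u,\Pi h_v)+\det(\Pi h_u,g_v)$, and $\Pi$ is parallel transport from $h$ to $g$.

By \eqref{eq:inclusion} and the monotonicity of $\partial s$, we have $(|g_u|-|h_u|)(|g_v|-|h_v|)\ge0$. Hence
\[
M\le|g_u||h_v|+|h_u||g_v|\le J_g+J_h .
\]
Stokes' theorem, valid for continuous $W^{1,2}$ maps, now gives
\[
\int_X(\cosh r-1)(J_g+J_h)\le0 .
\]
So on the open set $\{r>0\}$ both Jacobians vanish almost everywhere. By \eqref{eq:inclusion}, $g_u=h_u=0$ there. If this set were nonempty, then $r$ and both lifted maps would be constant along almost every horizontal trajectory that meets it. But these trajectories are unbounded in $\tilde X$, and the lifted maps are proper. So $r=0$.
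\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a realization and a subsequence as in Proposition~\ref{pr:hom}. By Section~\ref{sec:compact}, the pairs $(h_n,-2q_n/n^2)$ are precompact. Let $(h,\phi)$ be a limit.

Suppose that $X\ne Y$. Then $\phi\ne0$ by Proposition~\ref{pr:zero}. By Propositions~\ref{pr:min} and~\ref{pr:unique}, $h$ is the unique minimizer of $\sE$.

This also shows that $\Psi(K)>0$ for $K>1$. Otherwise, for $X\ne Y$ close to $Y$, the many $K$-quasiconformal diffeomorphisms in $\sH$ would all be minimizers. So $\Psi$ is strictly increasing, and $\sE(g)=0$ only for conformal $g$.

If $X=Y$, the conformal map is therefore the unique minimizer. The limit $h$ equals it, by Proposition~\ref{pr:zero} if $\phi=0$ and by Proposition~\ref{pr:min} otherwise.

Thus every sequence of integers has a subsequence along which $h_n$ converges almost surely to the minimizer. This is convergence in probability, and proves (i).

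For (ii), let $X\ne Y$. The upper bound on $\|q_n\|$ was proved in Section~\ref{sec:compact}. By \eqref{eq:dual}, every limit $\phi$ satisfies $\|\phi\|\ge2\sE(h)>0$, which gives the lower bound. By \eqref{eq:inclusion}, the Beltrami coefficient of $h$ is $-k\bar\phi/|\phi|$ with $0\le k\le1$. As $h$ is not conformal, $k>0$ on a set of positive measure. The ratio of two limits $\phi$ is a meromorphic function that is positive on this set, so it is a positive constant. Hence $q=-\phi/\|\phi\|$ is determined by $h$, and $q_n/\|q_n\|\to q$ in probability.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ah} L.~Ahlfors, \emph{On quasiconformal mappings}, J. Analyse Math. 3 (1954).
\bibitem{BW} F.~Bonsante and M.~Wolf, \emph{Projective rigidity of circle packings}, arXiv:2307.08972.
\bibitem{BS} P.~Bowers and K.~Stephenson, \emph{Uniformizing dessins and Bely\u\i\ maps via circle packing}, Mem. Amer. Math. Soc. 170 (2004).
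\bibitem{Br} W.~Br\"agger, \emph{Kreispackungen und Triangulierungen}, Enseign. Math. 38 (1992).
\bibitem{CKP} H.~Cohn, R.~Kenyon and J.~Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).
\bibitem{CdV} Y.~Colin de Verdi\`ere, \emph{Un principe variationnel pour les empilements de cercles}, Invent. Math. 104 (1991).
\bibitem{CM} M.~Culler and J.~Morgan, \emph{Group actions on $\R$-trees}, Proc. London Math. Soc. 55 (1987).
\bibitem{Du1} D.~Dumas, \emph{Grafting, pruning, and the antipodal map on measured laminations}, J. Differential Geom. 74 (2006).
\bibitem{Du2} D.~Dumas, \emph{The Schwarzian derivative and measured laminations on Riemann surfaces}, Duke Math. J. 140 (2007).
\bibitem{EM} D.~Epstein and A.~Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111 (1987).
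\bibitem{HT} \emph{From harmonic maps to Teichm\"uller maps: optimal metrics for mean distortion}, arXiv:2612.45663.
\bibitem{HS1} Z.-X.~He and O.~Schramm, \emph{Hyperbolic and parabolic packings}, Discrete Comput. Geom. 14 (1995).
\bibitem{HS2} Z.-X.~He and O.~Schramm, \emph{On the convergence of circle packings to the Riemann map}, Invent. Math. 125 (1996).
\bibitem{IM} O.~Ivrii and V.~Markovi\'c, \emph{Homogenization of random quasiconformal mappings and random Delauney triangulations}, J. Differential Geom. 124 (2023).
\bibitem{IO} T.~Iwaniec and J.~Onninen, \emph{Mappings of least Dirichlet energy and their Hopf differentials}, Arch. Ration. Mech. Anal. 209 (2013).
\bibitem{JKO} V.~Jikov, S.~Kozlov and O.~Oleinik, \emph{Homogenization of differential operators and integral functionals}, Springer, 1994.
\bibitem{Ke} H.~Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986.
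\bibitem{Ki} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. 121 (1994).
\bibitem{KMT} S.~Kojima, S.~Mizushima and S.~P.~Tan, \emph{Circle packings on surfaces with projective structures}, J. Differential Geom. 63 (2003); \emph{Circle packings on surfaces with projective structures and uniformization}, Pacific J. Math. 225 (2006).
\bibitem{KP} R.~Kulkarni and U.~Pinkall, \emph{A canonical metric for M\"obius structures and its applications}, Math. Z. 216 (1994).
\bibitem{La1} W.~Y.~Lam, \emph{Quadratic differentials and circle patterns on complex projective tori}, Geom. Topol. 25 (2021).
\bibitem{La2} W.~Y.~Lam, \emph{Space of circle patterns on tori and its symplectic form}, arXiv:2406.06733.
\bibitem{LX} S.~Li and X.~Xiang, \emph{Projective circle packings in a prescribed conformal class}, arXiv:2612.20434.
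\bibitem{MY} G.~Martin and C.~Yao, \emph{On the uniqueness of extremal mappings of finite distortion}, arXiv:2207.05935.
\bibitem{Mi} S.~Mizushima, \emph{Circle packings on complex affine tori}, Osaka J. Math. 37 (2000).
\bibitem{Ol} F.~Olver, \emph{Asymptotics and special functions}, Academic Press, 1974.
\bibitem{Ri} S.~Rickman, \emph{Quasiregular mappings}, Springer, 1993.
\bibitem{RS} B.~Rodin and D.~Sullivan, \emph{The convergence of circle packings to the Riemann mapping}, J. Differential Geom. 26 (1987).
\bibitem{SY} J.-M.~Schlenker and A.~Yarmola, \emph{Properness for circle packings and Delaunay circle patterns on complex projective structures}, arXiv:1806.05254.
\bibitem{Sc1} O.~Schramm, \emph{Rigidity of infinite (circle) packings}, J. Amer. Math. Soc. 4 (1991).
\bibitem{Sc2} O.~Schramm, \emph{Transboundary extremal length}, J. Anal. Math. 66 (1995).
\bibitem{Wo} M.~Wolf, \emph{On realizing measured foliations via quadratic differentials of harmonic maps to $\R$-trees}, J. Anal. Math. 68 (1996).
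\end{thebibliography}

\end{document}
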